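\documentclass[12pt,a4paper,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsthm,amsfonts,amsmath,amssymb,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\si}{\sigma}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ta}{\tilde{a}}
\newcommand{\tX}{\tilde{X}}
\newcommand{\tY}{\tilde{Y}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\title[Two weight inequalities in several parameters]{Two weight $L^{p}$-inequalities for the double Hilbert transform and the strong maximal function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study multi-parameter two weight $L^p\to L^q$-inequalities for arbitrary Radon measures. If $1<p<q<\infty$, then multiple Hilbert transforms, products of Riesz transforms and product fractional integrals are bounded if and only if a Muckenhoupt type condition over rectangles holds.

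If $1<q\le p<\infty$, then every non-negative matrix is reproduced by the double Hilbert transform and two weights, with the same norm and the same testing constants up to an arbitrarily small error. We deduce that the two weight $T1$ theorem is false in two parameters, already for $p=q=2$. The operator can be unbounded although the direct and the dual quadratic testing conditions hold over all Borel sets, together with the quadratic Muckenhoupt--Poisson conditions.

For the strong maximal function, testing over rectangles suffices if $p<q$, whereas testing over all Borel sets does not suffice if $q\le p$.
\end{abstract}

\maketitle

\section{Introduction}

This note deals with \emph{two weight norm inequalities} for operators that are adapted to several independent dilations. The model case is the double Hilbert transform
\begin{equation*}
T^{\si}f(x)=\int_{\R^2}\frac{f(y)\ud\si(y)}{(x_1-y_1)(x_2-y_2)},
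\end{equation*}
whose formal adjoint is $T^w$. Given $1<p,q<\infty$, one wants to describe the Radon measures $\si$ and $w$ for which
\begin{equation}\label{two weight}
\|T^{\si}f\|_{L^q(w)}\le C\|f\|_{L^p(\si)}.
\end{equation}

In one parameter such questions are answered by \emph{testing conditions}. E.~Sawyer \cite{S1,S3} proved that for the maximal function and for fractional integrals it is enough to check the inequality, and in the linear case also its dual, on indicators of cubes. For the Hilbert transform and $p=q=2$, testing and a Muckenhoupt--Poisson condition characterize the inequality. This is the two weight $T1$ theorem of M.~Lacey, E.~Sawyer, C.-Y.~Shen and I.~Uriarte-Tuero \cite{LSSU,L}, extended to general measures by T.~Hyt\"onen \cite{H}. Its direct analogue fails for $p=q\ne2$ \cite{ALSU}. To deal with general exponents, E.~Vuorinen \cite{V} introduced \emph{quadratic} testing and Muckenhoupt conditions, and proved a $T1$ theorem for dyadic shifts for all $1<p,q<\infty$. The corresponding statement for the Hilbert transform was conjectured in \cite{HV}. See \cite{SWi} for results in this direction, and \cite{LSSW} for recent work on Riesz transforms.

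Much less is known in several parameters. Sawyer \cite{S2} solved the problem for the two-dimensional Hardy operator, and V.~Stepanov and E.~Ushakova \cite{SU} showed that one of his three conditions suffices if $p<q$. For the strong maximal function, testing over unions of rectangles is sufficient provided that the maximal operator formed with $\si$-averages is bounded; see B.~Jawerth \cite{J}. Product fractional integrals have been treated under doubling type or bump assumptions \cite{TY,SWa2}, and E.~Sawyer and Z.~Wang \cite{SWa1} showed that the plain Muckenhoupt condition over rectangles is not enough. The Carleson embedding over dyadic rectangles has been characterized for coefficients of product form \cite{AMPVZ}. For general coefficients P.~Mozolyako, G.~Psaromiligkos and A.~Volberg \cite{MPV} constructed counterexamples to the natural testing conditions for this embedding; their work is the closest predecessor of our negative results. As far as we know, \eqref{two weight} has not been characterized for arbitrary measures for any pair of exponents, and it has been open whether a $T1$ theorem of the one-parameter form holds.

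We characterize \eqref{two weight} for $p<q$, and disprove the $T1$ theorem for all the remaining exponents. The following statement is a special case of Theorems \ref{off diagonal} and \ref{counterexample}. For an interval $I$ with centre $c(I)$, write $\tau_I(t):=1_{\complement 3I}(t)|t-c(I)|^{-1}$.

\begin{theorem}\label{main}
Let $1<p,q<\infty$.
\begin{itemize}
\item[a)] Suppose $p<q$, and let $\si$ and $w$ be any Radon measures on $\R^2$. Then the best constant in \eqref{two weight} is comparable to
\begin{equation}\label{intro Apq}
\sup\ \|u_1\otimes u_2\|_{L^{p'}(\si)}\|v_1\otimes v_2\|_{L^q(w)},
\end{equation}
where the supremum is over all intervals $I_1,I_2$ and the four choices with $\{u_i,v_i\}=\{1_{I_i},\tau_{I_i}\}$ for $i=1,2$.
\item[b)] Suppose $q\le p$. There exist locally bounded weights $\si$ and $w$ on $\R^2$ such that \eqref{two weight} fails, although \eqref{intro Apq} is finite and the inequalities
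\begin{align*}
\Big\|\Big(\sum_l (c_lT^{\si}1_{E_l})^2\Big)^{\frac12}\Big\|_{L^q(w)}&\le C\Big\|\Big(\sum_l c_l^21_{E_l}\Big)^{\frac12}\Big\|_{L^p(\si)},\\
\Big\|\Big(\sum_l (c_lT^{w}1_{E_l})^2\Big)^{\frac12}\Big\|_{L^{p'}(\si)}&\le C\Big\|\Big(\sum_l c_l^21_{E_l}\Big)^{\frac12}\Big\|_{L^{q'}(w)}
\end{align*}
hold for all real numbers $c_l$ and all Borel sets $E_l\subset\R^2$.
\end{itemize}
\end{theorem}

Part a) holds with any number of parameters, and also for products of vector Riesz transforms and for product fractional integrals. For one-parameter fractional integrals a characterization of this kind is classical; see \cite{SWh}.

In part b) the weights also satisfy the quadratic versions of the Muckenhoupt--Poisson conditions, and both $T^\si$ and $T^w$ satisfy the weak type inequality. L.~Carleson's example \cite{C} teaches that in product theory one should test over open sets instead of rectangles. Here no class of sets is large enough. The same construction shows that the theorem of \cite{V} has no bi-parameter version, even for shifts of complexity zero.

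The reason behind b) is Theorem \ref{universality}: for $q\le p$ the double Hilbert transform can imitate \emph{any} matrix with non-negative entries. Hence any estimate of its norm by testing and Muckenhoupt constants would give an estimate of the norm of every such matrix by its testing constants. In Section \ref{maximal section} we find the same division between $p<q$ and $q\le p$ for the strong maximal function.

The positive results come from repeated use of the bisection argument of M.~Christ and A.~Kiselev \cite{CK}. The negative ones combine two known devices. One is the $\Z/2$-homology cover of a graph, which lies naturally in a discrete cube (compare \cite{AGS}). The other is the reversal of digits familiar from van der Corput's point set, which we use to map the cube into the plane.

Let us also say what is not proved. For $q\le p$ we offer no criterion to replace testing; by Theorem \ref{universality}, such a criterion would have to apply to all non-negative matrices. Our weights are far from doubling, and we do not treat the question of a $T1$ theorem for doubling measures.

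\section{Set up and preliminaries}

Fix a splitting $\R^N=\R^{N_1}\times\dots\times\R^{N_m}$ and numbers $\lambda_1,\dots,\lambda_m>0$, and write $x=(x_1,\dots,x_m)$. A \emph{rectangle} is a product $R=Q_1\times\dots\times Q_m$ of closed cubes $Q_i\subset\R^{N_i}$ with sides parallel to the axes. The centre and the side length of a cube are $c(Q)$ and $l(Q)$, and $|\cdot|_\infty$ is the maximum norm. Our kernels are
\begin{equation*}
K(x,y):=\bigotimes_{i=1}^m\frac{x_i-y_i}{|x_i-y_i|^{\lambda_i+1}},\qquad
k(x,y):=|K(x,y)|=\prod_{i=1}^m|x_i-y_i|^{-\lambda_i},
\end{equation*}
both defined to be zero if $x_i=y_i$ for some $i$. Thus $K$ is the kernel of a product of vector Riesz transforms, and $k$ is that of a product fractional integral if $\lambda_i<N_i$. The \emph{planar case} means $m=2$ and $N_i=\lambda_i=1$, where $K$ is the kernel of the double Hilbert transform. The constants implied by $\lesssim$ and $\simeq$ depend only on $p$, $q$ and the numbers $N_i,\lambda_i$. We agree that $0\cdot\infty=0$.

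\subsection*{Norms and testing constants}
Let $(X,w)$ and $(Y,\si)$ be $\si$-finite measure spaces, and let $h$ be a kernel on $X\times Y$ which is non-negative, or bounded with both measures finite. For weights on $\R^N$ we take $X=\{w>0\}$ and $Y=\{\si>0\}$. Put $T_hf(x):=\int h(x,y)f(y)\ud\si(y)$, and let $\cN(h)$ be the norm of $T_h\colon L^p(\si)\to L^q(w)$.

Two subsets of $\R^N$ are \emph{separated} if their projections onto each $\R^{N_i}$ are disjoint. For the singular kernel $K$ we let $\cN(K)$ be the best constant in
\begin{equation*}
\Big|\iint K(x,y)f(y)g(x)\ud\si(y)\ud w(x)\Big|\le\cN(K)\|f\|_{L^p(\si)}\|g\|_{L^{q'}(w)}
\end{equation*}
for bounded $f$ and $g$ with separated compact supports. This is the weakest usual interpretation of \eqref{two weight}. At the other extreme, $\cN(k)$ controls all truncations, including the maximal ones. Our results do not depend on the choice.

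The testing constant over all sets and its quadratic version are the best constants in
\begin{align*}
\|T_h1_E\|_{L^q(w)}&\le\cT(h)\,\si(E)^{\frac1p},\\
\Big\|\Big(\sum_l(c_lT_h1_{E_l})^2\Big)^{\frac12}\Big\|_{L^q(w)}&\le\cQ(h)\Big\|\Big(\sum_lc_l^21_{E_l}\Big)^{\frac12}\Big\|_{L^p(\si)},
\end{align*}
where $E$ and $E_l$ are arbitrary measurable sets. The same constants for the adjoint, acting from $L^{q'}(w)$ into $L^{p'}(\si)$, are denoted by $\cT^*(h)$ and $\cQ^*(h)$.

We treat the Muckenhoupt type conditions all at once. For $h\ge0$ let $\cA(h)$ be the best constant such that
\begin{equation}\label{quadratic A}
\Big\|\Big(\sum_l\Big(v_l\int u_lf_l\ud\si\Big)^2\Big)^{\frac12}\Big\|_{L^q(w)}\le\cA(h)\Big\|\Big(\sum_lf_l^2\Big)^{\frac12}\Big\|_{L^p(\si)}
\end{equation}
whenever $u_l,v_l\ge0$ and $v_l(x)u_l(y)\le h(x,y)$ on $X\times Y$. Suppose that we are in the planar case and that $X$ and $Y$ are separated. Then the kernels
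\begin{equation*}
\frac{1_R(x)1_R(y)}{|R|}\qquad\text{and}\qquad\prod_{i=1}^2\frac{l(Q_i)}{(l(Q_i)+|x_i-c(Q_i)|)(l(Q_i)+|y_i-c(Q_i)|)}
\end{equation*}
are at most $k(x,y)$. Thus $\cA(k)<\infty$ implies the rectangular version of the quadratic $\mathscr A_{p,q}$-condition of \cite{V}, and also its version with Poisson tails on both measures.

For $h\ge0$ all these constants increase with $h$. They are at most $\cN(h)$, because $(\sum(T_hf_l)^2)^{1/2}\le T_h((\sum f_l^2)^{1/2})$. A constant kernel $\eta>0$ has norm
\begin{equation}\label{constant kernel}
\cN(\eta)=\eta\,w(X)^{\frac1q}\si(Y)^{\frac1{p'}},
\end{equation}
and a uniform change of size $\eta$ in the kernel changes $\cN,\cT,\cT^*,\cQ$ and $\cQ^*$ by at most this amount.

The next lemma will let us pass from point masses to weights.

\begin{lem}\label{thickening}
Let $X$ and $Y$ be finite, $h\ge0$, and let $(\Omega,\mathbb P)$ be a probability space. None of the above constants changes if $X$ and $Y$ are replaced by $X\times\Omega$ and $Y\times\Omega$, with $h$ independent of the new variables.
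\end{lem}

\begin{proof}
Functions independent of the new variable show that the constants do not decrease. The new operator is $f\mapsto\int_\Omega T_h(f(\cdot,z))\ud\mathbb P(z)$, sections of indicators are indicators, and
\begin{equation*}
\int_\Omega\|F(\cdot,z)\|_{L^p(\si)}\ud\mathbb P(z)\le\|F\|_{L^p(\si\times\mathbb P)}.
\end{equation*}
So by Minkowski's inequality the norm and the testing constants do not increase. The same argument applies to \eqref{quadratic A}, once $f_l$ is replaced by $|f_l|$ and $u_l,v_l$ by their suprema over $\Omega$.
\end{proof}

\subsection*{Bisection}
The following variant of the argument in \cite{CK} is the only place where we use the assumption $p<q$.

\begin{lem}\label{bisection}
Let $1<p<q<\infty$, let $h\ge0$ be bounded and let both measures be finite. Suppose $\varphi\colon X\to\R$ and $\psi\colon Y\to\R$ are measurable. For $t\in\R$ let $h_t$ be the restriction of $h$ to the pairs $(x,y)$ such that $t$ belongs to the closed interval with endpoints $\varphi(x)$ and $\psi(y)$. Then
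\begin{equation*}
\cN(h)\le\big(1-2^{\frac1q-\frac1p}\big)^{-1}\sup_t\cN(h_t).
\end{equation*}
\end{lem}

\begin{proof}
Take $f,g\ge0$ with $\|f\|_{L^p(\si)}=\|g\|_{L^{q'}(w)}=1$, and let $t$ be a median of $\psi$ with respect to $f^p\ud\si$. Let $f_\pm$ be the restrictions of $f$ to $\{\pm(\psi-t)>0\}$, and $g_\pm$ those of $g$ to $\{\pm(\varphi-t)>0\}$. Then $\|f_\pm\|_{L^p(\si)}\le2^{-1/p}$, and
\begin{align*}
\int gT_hf\ud w&\le\cN(h_t)+\cN(h)\sum_\pm\|f_\pm\|_{L^p(\si)}\|g_\pm\|_{L^{q'}(w)}\\
&\le\cN(h_t)+2^{\frac1q-\frac1p}\cN(h).
\end{align*}
Since $\cN(h)<\infty$, the last term can be absorbed.
\end{proof}

\section{The rectangular $A_{p,q}$-condition}

For a cube $Q\subset\R^{N_i}$ put $\tau_Q(z):=1_{\complement3Q}(z)|z-c(Q)|^{-\lambda_i}$. If $R=Q_1\times\dots\times Q_m$ and $S\subset\{1,\dots,m\}$, let
\begin{equation*}
u_{R,S}(y):=\prod_{i\in S}1_{Q_i}(y_i)\prod_{i\notin S}\tau_{Q_i}(y_i).
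\end{equation*}
The measures satisfy the \emph{rectangular $A_{p,q}$-condition} if
\begin{equation}\label{Apq}
[\si,w]_{p,q}:=\sup_{R,S}\|u_{R,S}\|_{L^{p'}(\si)}\|u_{R,\complement S}\|_{L^q(w)}<\infty.
\end{equation}
So in each parameter one measure is integrated over a cube, and the other one against a tail away from the cube. In the planar case this is \eqref{intro Apq}. Since $u_{R,\complement S}(x)u_{R,S}(y)\lesssim k(x,y)$, we always have $[\si,w]_{p,q}\lesssim\cA(k)$.

\begin{theorem}\label{off diagonal}
Let $1<p<q<\infty$, and let $\si$ and $w$ be Radon measures on $\R^N$. Then
\begin{equation*}
\cN(K)\simeq\cN(k)\simeq[\si,w]_{p,q}.
\end{equation*}
\end{theorem}

In particular, cancellation plays no role for $p<q$. If the multiple Hilbert transform is bounded, then so is every integral operator whose kernel is dominated by $k$.

\begin{proof}
Clearly $\cN(K)\le\cN(k)$.

\subsection*{Necessity of the condition}
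Fix $R$ and $S$. Divide each $\complement3Q_i$ into $2N_i$ pieces, on each of which $|z-c(Q_i)|_\infty=\pm(z-c(Q_i))\cdot e$ for a fixed sign and a fixed coordinate vector $e$. If $z$ is in such a piece and $z'\in Q_i$, then
\begin{equation*}
\pm(z-z')\cdot e\simeq|z-z'|\simeq|z-c(Q_i)|.
\end{equation*}
Choose one piece for every $i$. This gives restrictions $u$ of $u_{R,S}$ and $v$ of $u_{R,\complement S}$ with separated supports. On the set where $v(x)u(y)\neq0$, one component of $K$ has constant sign and is comparable to $v(x)u(y)$ in size. Using non-negative $f$ and $g$ that vanish where $u$ and $v$ do, respectively, we get $\|u\|_{L^{p'}(\si)}\|v\|_{L^q(w)}\lesssim\cN(K)$. Summing over the choices gives $[\si,w]_{p,q}\lesssim\cN(K)$.

\subsection*{Sufficiency of the condition}
By monotone convergence we may restrict the measures to a bounded set, and $k$ to the pairs with $|x_i-y_i|_\infty>\varepsilon$ for all $i$. Then Lemma \ref{bisection} applies to this kernel and to all of its restrictions.

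Apply the lemma $N$ times, with $\varphi$ and $\psi$ equal to each of the real coordinates in turn. It is then enough to estimate the restriction of the kernel to the pairs for which a fixed point $t\in\R^N$ lies between $x$ and $y$ in every coordinate. For such pairs
\begin{equation}\label{between}
\max\big(|x_i-t_i|_\infty,|y_i-t_i|_\infty\big)\le|x_i-y_i|_\infty,\qquad i=1,\dots,m.
\end{equation}
Apply the lemma $m$ more times, with $\varphi(x)=|x_i-t_i|_\infty$ and $\psi(y)=|y_i-t_i|_\infty$. We are left with the restriction $h$ to the pairs for which, in addition, a fixed number $r_i$ lies between $|x_i-t_i|_\infty$ and $|y_i-t_i|_\infty$ for each $i$.

Put $\rho_i:=\max(r_i,\varepsilon)$. Suppose $h(x,y)\ne0$. Then one of the points $x_i,y_i$, call it $z$, belongs to the cube $\{|\cdot-t_i|_\infty\le\rho_i\}$. By \eqref{between} and the truncation, the other point $z'$ satisfies $|z-z'|_\infty\ge\rho_i$. Cover this cube by $6^{N_i}$ cubes of side length $\rho_i/3$. If $Q$ is one of them and $z\in Q$, then $z'\notin3Q$ and $|z'-c(Q)|\simeq|z-z'|$, so that
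\begin{equation*}
|z-z'|^{-\lambda_i}\lesssim1_Q(z)\tau_Q(z').
\end{equation*}
Multiplying over $i$, we find that $h$ is dominated by a constant times the sum of $2^m6^N$ kernels of the form $u_{R,\complement S}(x)u_{R,S}(y)$. Each of these has norm at most $[\si,w]_{p,q}$.
\end{proof}

\section{Matrices and their covers}

By a \emph{matrix} we mean a kernel $a\ge0$ on $X_0\times Y_0$, where $X_0$ and $Y_0$ are disjoint finite sets. They carry measures $w_0$ and $\si_0$ which give every point a positive mass. The \emph{graph} of $a$ has the vertices $X_0\cup Y_0$ and the edges $\Gamma:=\{(i,j):a(i,j)>0\}$. In this section the graph is assumed to be connected.

\subsection*{The cover}
We compute modulo $2$ in the cube $\{0,1\}^\Gamma$, whose unit vectors are $\delta_e$, $e\in\Gamma$. Define a linear map $\partial\colon\{0,1\}^\Gamma\to\{0,1\}^{X_0\cup Y_0}$ by $\partial\delta_{(i,j)}:=\delta_i+\delta_j$. Fix a vertex $o$, and for each vertex $v$ let
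\begin{equation*}
Z_v:=\big\{\xi\in\{0,1\}^\Gamma:\partial\xi=\delta_v+\delta_o\big\}.
\end{equation*}
A path from $o$ to $v$ gives an element of $Z_v$. Thus the sets $Z_v$ are distinct cosets of $\ker\partial$, and they have a common cardinality $D$, which is a power of two. Put
\begin{equation*}
\tX:=\bigcup_{i\in X_0}Z_i,\qquad\tY:=\bigcup_{j\in Y_0}Z_j.
\end{equation*}
Let $\tilde w$ give the mass $w_0(i)/D$ to each point of $Z_i$, and let $\tilde\si$ give the mass $\si_0(j)/D$ to each point of $Z_j$.

Call $\xi\in Z_i\subset\tX$ and $\zeta\in Z_j\subset\tY$ \emph{adjacent} if $\xi+\zeta=\delta_e$ for some $e\in\Gamma$. Applying $\partial$ shows that then $e=(i,j)$. Conversely, for $(i,j)\in\Gamma$ the map $\xi\mapsto\xi+\delta_{(i,j)}$ is a bijection from $Z_i$ onto $Z_j$. The \emph{cover} of $a$ is the kernel $\ta$ on $\tX\times\tY$ which equals $Da(i,j)$ on adjacent pairs in $Z_i\times Z_j$, and vanishes on non-adjacent pairs. Hence
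\begin{equation}\label{cover operator}
T_{\ta}f(\xi)=\sum_{j:(i,j)\in\Gamma}a(i,j)\si_0(j)f(\xi+\delta_{(i,j)}),\qquad\xi\in Z_i.
\end{equation}

\begin{lem}\label{same constants}
If $1<q\le p<\infty$, then $\cN(\ta)=\cN(a)$, $\cT(\ta)=\cT(a)$ and $\cT^*(\ta)=\cT^*(a)$.
\end{lem}

\begin{proof}
Functions that are constant on each $Z_v$ give ``$\ge$'' in all three cases. For the converse, equip each $Z_v$ with the uniform probability measure. Given $f$ on $\tY$, put $F(j):=\|f\|_{L^p(Z_j)}$. By \eqref{cover operator} and $q\le p$ we have $\|T_{\ta}f\|_{L^q(Z_i)}\le T_aF(i)$. Since $\|F\|_{L^p(\si_0)}=\|f\|_{L^p(\tilde\si)}$, it follows that $\cN(\ta)\le\cN(a)$.

Next let $E\subset\tY$, and put $t_j:=\#(E\cap Z_j)/D$ and $E_s:=\{j:t_j>s\}$. If $g\ge0$ is a function on $Z_i$ with decreasing rearrangement $g^*$ on $(0,1)$, then \eqref{cover operator} gives
\begin{equation*}
\int_{Z_i}g\,T_{\ta}1_E\le\sum_ja(i,j)\si_0(j)\int_0^{t_j}g^*(s)\ud s=\int_0^1g^*(s)\,T_a1_{E_s}(i)\ud s.
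\end{equation*}
By duality $\|T_{\ta}1_E\|^q_{L^q(Z_i)}\le\int_0^1(T_a1_{E_s}(i))^q\ud s$. We sum over $i$ against $w_0$ and use Jensen's inequality to get
\begin{equation*}
\|T_{\ta}1_E\|_{L^q(\tilde w)}^q\le\cT(a)^q\int_0^1\si_0(E_s)^{\frac qp}\ud s\le\cT(a)^q\,\tilde\si(E)^{\frac qp}.
\end{equation*}
The construction is symmetric in $X_0$ and $Y_0$, and $p'\le q'$. So the same argument applies to $\cT^*$.
\end{proof}

Passing to the cover thus keeps the norm and the testing constants. It destroys, however, all large blocks of rank one, and these are what the Muckenhoupt type conditions detect.

\begin{lem}\label{stars}
Suppose $u,v\ge0$, $\eta>0$ and $v(\xi)u(\zeta)\le\ta(\xi,\zeta)+\eta$ on $\tX\times\tY$. Then there are $\xi_0\in\tX$ and $\zeta_0\in\tY$ such that
\begin{equation*}
v(\xi)u(\zeta)\le\ta(\xi,\zeta)1_{\{\xi_0\}}(\xi)+\ta(\xi,\zeta)1_{\{\zeta_0\}}(\zeta)+\eta.
\end{equation*}
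\end{lem}

\begin{proof}
We first show that two distinct points $\xi\in Z_i$ and $\xi'$ of $\tX$ cannot have two common adjacent points. Such points would be $\xi+\delta_{(i,j)}$ and $\xi+\delta_{(i,j')}$ with $j\ne j'$. In a cube this forces $\xi'=\xi+\delta_{(i,j)}+\delta_{(i,j')}$. But then $\partial\xi'+\delta_o=\delta_i+\delta_j+\delta_{j'}$, which contradicts $\xi'\in\tX$.

Let $\xi_0$ and $\zeta_0$ be points where $v$ and $u$ attain their maxima. Only the case $\xi\ne\xi_0$, $\zeta\ne\zeta_0$ needs a proof. One of the four pairs in $\{\xi,\xi_0\}\times\{\zeta,\zeta_0\}$ is not adjacent, so $v\otimes u\le\eta$ at that pair. Among the four values of $v\otimes u$, the smallest is $v(\xi)u(\zeta)$.
\end{proof}

\subsection*{Placing the cover in the plane}

\begin{lem}\label{embedding}
Consider the planar case and let $\eta>0$. There are congruent squares $P_\xi$, $\xi\in\tX\cup\tY$, with pairwise separated closures, such that
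\begin{equation}\label{approximation}
|K(x,y)-\ta(\xi,\zeta)|\le\eta\qquad\text{for }x\in P_\xi,\ y\in P_\zeta,\ \xi\in\tX,\ \zeta\in\tY.
\end{equation}
If all non-zero entries of $a$ equal $1$, we can also arrange that for every $\xi\in\tX$ some rectangle of area $24/D$ contains $P_\xi$ and all $P_\zeta$ with $\zeta$ adjacent to $\xi$.
\end{lem}

\begin{proof}
Partition $\Gamma$ into groups $\Gamma_1,\Gamma_2,\dots$ so that the edges of each group have a common vertex in $X_0$. Let $s(e)$ be the index of the group containing $e$. Choose $\alpha_e\in[1,2]$, and define $\beta_e$ by
\begin{equation*}
\alpha_e\beta_e=\frac1{Da(e)}.
\end{equation*}
We require that no non-trivial sum $\sum_{e\in\Gamma_s}\epsilon_e\alpha_e$ or $\sum_{e\in\Gamma_s}\epsilon_e\beta_e$ with $\epsilon_e\in\{-1,0,1\}$ vanishes. This holds for almost every choice of the $\alpha_e$, and for every choice if the groups are singletons. For a large number $L$ define
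\begin{equation}\label{digits}
\Pi(\xi):=\Big(\sum_{e\in\Gamma}\xi_e\alpha_eL^{-s(e)},\ \sum_{e\in\Gamma}\xi_e\beta_eL^{s(e)}\Big),
\end{equation}
where $\xi_e\in\{0,1\}$ is now regarded as a real number.

Let $\xi\ne\zeta$ be points of the cube, and let $\Gamma_s$ and $\Gamma_{s'}$ be the first and the last group on which they differ. For large $L$,
\begin{equation}\label{separation}
|\Pi_1(\xi)-\Pi_1(\zeta)|\ge cL^{-s},\qquad|\Pi_2(\xi)-\Pi_2(\zeta)|\ge cL^{s'},
\end{equation}
with $c>0$ independent of $L$. In particular, both coordinates of $\Pi$ are injective.

Now let $\xi\in Z_i\subset\tX$ and $\zeta\in Z_j\subset\tY$. If they are adjacent and $e=(i,j)$, then
\begin{equation}\label{edge}
\Pi(\xi)-\Pi(\zeta)=\pm\big(\alpha_eL^{-s(e)},\beta_eL^{s(e)}\big),
\end{equation}
and so $K(\Pi(\xi),\Pi(\zeta))=1/(\alpha_e\beta_e)=\ta(\xi,\zeta)$.

If they are not adjacent, we claim that $s<s'$. Otherwise $\xi+\zeta$ is supported on a single group. The edges of a group have distinct endpoints in $Y_0$, and $\partial(\xi+\zeta)=\delta_i+\delta_j$ contains only one vertex of $Y_0$. So $\xi+\zeta$ would be a single edge, which proves the claim. By \eqref{separation} we get $|K(\Pi(\xi),\Pi(\zeta))|\le c^{-2}L^{-1}$.

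Fix $L$ so large that this is less than $\eta/2$. By continuity, the squares $P_\xi:=\Pi(\xi)+[0,\delta)^2$ satisfy \eqref{approximation} when $\delta$ is small.

For the last assertion, let each group consist of all the edges at one vertex of $X_0$. Let $\xi\in Z_i$, and let $\Gamma_s$ be the group of $i$. We have $\alpha_e\le2$ and $\beta_e\le1/D$. By \eqref{edge}, the rectangle with centre $\Pi(\xi)$ and side lengths $6L^{-s}$ and $4L^s/D$ has the required property if $\delta$ is small.
\end{proof}

Spread the mass of each point of $\tX\cup\tY$ uniformly over its square. This gives bounded, compactly supported weights $w$ and $\si$ with separated supports, which we call a \emph{model of $a$ with accuracy $\eta$}. We regard $\ta$ as a kernel that is constant on each $P_\xi\times P_\zeta$; by Lemma \ref{thickening} this does not affect its constants. On $X\times Y$ we then have
\begin{equation}\label{model}
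|K-\ta|\le\eta\qquad\text{and}\qquad k\le\ta+\eta.
\end{equation}

\section{The double Hilbert transform}\label{Hilbert section}

We work in the planar case until the last subsection. The first theorem says that for $q\le p$ the double Hilbert transform is as complicated as a general positive operator, and that the Muckenhoupt type condition need not carry any additional information.

\begin{theorem}\label{universality}
Let $a$ be any matrix with non-negative entries and let $\varepsilon>0$. There are bounded, compactly supported weights $\si$ and $w$ on $\R^2$, with separated supports, such that for all $1<q\le p<\infty$
\begin{equation*}
|\cN(K)-\cN(a)|+|\cT(K)-\cT(a)|+|\cT^*(K)-\cT^*(a)|\le\varepsilon
\end{equation*}
and $[\si,w]_{p,q}\lesssim\cT(a)+\cT^*(a)+\varepsilon$.
\end{theorem}

\begin{proof}
The quantity \eqref{constant kernel} tends to zero with $\eta$, uniformly in $p$ and $q$. After adding a small constant to $a$, we may therefore assume that all entries are positive, so that the graph is connected. Take a model of $a$ with a small accuracy $\eta$. The first estimate follows from \eqref{model} and Lemma \ref{same constants}.

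For the second, recall that $u_{R,\complement S}\otimes u_{R,S}\lesssim k\le\ta+\eta$. Replace both factors by their suprema over each square, and apply Lemma \ref{stars}. The kernel $\ta(\xi,\zeta)1_{\{\zeta_0\}}(\zeta)$ has the norm
\begin{equation*}
\tilde\si(\{\zeta_0\})^{-\frac1p}\|T_{\ta}1_{\{\zeta_0\}}\|_{L^q(\tilde w)}\le\cT(\ta)=\cT(a).
\end{equation*}
In the same way, the norm of $\ta(\xi,\zeta)1_{\{\xi_0\}}(\xi)$ is at most $\cT^*(a)$.
\end{proof}

The second theorem contains part b) of Theorem \ref{main}.

\begin{theorem}\label{counterexample}
Let $1<q\le p<\infty$. There are locally bounded weights $\si$ and $w$ on $\R^2$, with separated supports, such that
\begin{equation*}
\cQ(k)+\cQ^*(k)+\cA(k)<\infty\qquad\text{but}\qquad\cN(K)=\infty.
\end{equation*}
\end{theorem}

Note that the testing conditions hold for the absolute value $k$ of the kernel. Hence they hold for $K$ and its truncations, and the indicators $1_{E_l}$ on the left hand side may be replaced by any functions with $|f_l|\le1_{E_l}$. Moreover, if $E\subset\{T_k|f|>t\}$ has finite $w$-measure, then
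\begin{equation*}
t\,w(E)\le\int_ET_k|f|\ud w\le\cT^*(k)\|f\|_{L^p(\si)}w(E)^{\frac1{q'}}.
\end{equation*}
So $T^\si$ maps $L^p(\si)$ into $L^{q,\infty}(w)$, and likewise $T^w$ maps $L^{q'}(w)$ into $L^{p',\infty}(\si)$.

\begin{proof}[Proof of Theorem \ref{counterexample}]
Let $X_0$ and $Y_0$ be two copies of $\{1,\dots,n\}$, and put
\begin{equation}\label{rank one}
\si_0(j):=2^{jp},\qquad w_0(i):=2^{iq'},\qquad a(i,j):=w_0(i)^{-\frac1q}\si_0(j)^{-\frac1{p'}}.
\end{equation}
This matrix has rank one, and therefore $\cN(\ta)=\cN(a)=n^{1/q+1/p'}$. Let $\gamma:=\min(1/2,1/p',1/q)$. The main step is to show that for small $\eta$
\begin{equation}\label{gain}
\cQ(\ta+\eta)+\cQ^*(\ta+\eta)+\cA(\ta+\eta)\lesssim n^{-\gamma}\cN(\ta).
\end{equation}

\subsection*{A square function}
For $F\ge0$ on $\tY$ define
\begin{equation*}
GF(\xi):=\Big(\sum_{\zeta\in\tY}\big(\ta(\xi,\zeta)\tilde\si(\{\zeta\})F(\zeta)\big)^2\Big)^{\frac12}.
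\end{equation*}
For $\xi\in Z_i$ this reads
\begin{equation*}
GF(\xi)=w_0(i)^{-\frac1q}\Big(\sum_{j=1}^n\big(2^jF(\xi+\delta_{(i,j)})\big)^2\Big)^{\frac12}.
\end{equation*}
The $\ell^2$-norm of $n$ numbers is at most $n^{(1/2-1/p)_+}$ times their $\ell^p$-norm. Using the uniform probability on each $Z_v$ and $q\le p$, we get
\begin{align*}
w_0(i)^{\frac1q}\|GF\|_{L^q(Z_i)}&\le n^{(\frac12-\frac1p)_+}\Big(\sum_j2^{jp}\|F\|_{L^p(Z_j)}^p\Big)^{\frac1p}\\
&=n^{(\frac12-\frac1p)_+}\|F\|_{L^p(\tilde\si)}.
\end{align*}
Summing the $q$th powers over $i$ gives
\begin{equation}\label{G bound}
\|GF\|_{L^q(\tilde w)}\le n^{\frac1q+(\frac12-\frac1p)_+}\|F\|_{L^p(\tilde\si)}\le n^{-\gamma}\cN(\ta)\|F\|_{L^p(\tilde\si)}.
\end{equation}
The data \eqref{rank one} and the number $\gamma$ are symmetric under the exchange of $(p,q,\si_0,w_0)$ and $(q',p',w_0,\si_0)$. So the square function of the transposed kernel satisfies the same bound from $L^{q'}(\tilde w)$ into $L^{p'}(\tilde\si)$.

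\subsection*{Quadratic testing}
A sum of distinct powers of two is at most twice its largest term. Hence \eqref{cover operator} gives $T_{\ta}1_E\le2G1_E$ for every $E\subset\tY$, and consequently
\begin{equation*}
\Big(\sum_l(c_lT_{\ta}1_{E_l})^2\Big)^{\frac12}\le2\,G\Big(\Big(\sum_lc_l^21_{E_l}\Big)^{\frac12}\Big).
\end{equation*}
By \eqref{G bound} we obtain $\cQ(\ta+\eta)\le2n^{-\gamma}\cN(\ta)+\cN(\eta)$. By symmetry the same holds for $\cQ^*$.

\subsection*{The quadratic Muckenhoupt condition}
Suppose $v_l\otimes u_l\le\ta+\eta$, and let $\xi_l$ and $\zeta_l$ be the points given by Lemma \ref{stars}. We may take $f_l\ge0$ in \eqref{quadratic A}. With $F:=(\sum f_l^2)^{1/2}$ we have
\begin{equation*}
v_l\int u_lf_l\ud\tilde\si\le1_{\{\xi_l\}}T_{\ta}f_l+T_{\ta}(1_{\{\zeta_l\}}f_l)+T_\eta f_l.
\end{equation*}
Grouping the indices $l$ according to the value of $\zeta_l$, we see that
\begin{equation*}
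\Big(\sum_l\big(T_{\ta}(1_{\{\zeta_l\}}f_l)\big)^2\Big)^{\frac12}\le GF.
\end{equation*}
So the middle terms are controlled by \eqref{G bound}. The adjoint of the map $(f_l)\mapsto(1_{\{\xi_l\}}T_{\ta}f_l)$ is $(g_l)\mapsto(T_{\ta}^*(1_{\{\xi_l\}}g_l))$, which has the form just treated, with the transposed kernel. Thus the first terms obey the same bound, by the duality of $L^p(\ell^2)$ and $L^{p'}(\ell^2)$. Altogether $\cA(\ta+\eta)\le2n^{-\gamma}\cN(\ta)+\cN(\eta)$, and \eqref{gain} follows.

\subsection*{Combining the examples}
By \eqref{model} and \eqref{gain}, a sufficiently accurate model of $a$ satisfies
\begin{equation*}
\cQ(k)+\cQ^*(k)+\cA(k)\lesssim n^{-\gamma}\cN(K),\qquad\cN(K)>0.
\end{equation*}
Multiplying $w$ by $c>0$ multiplies all the constants by $c^{1/q}$. So for $r=1,2,\dots$ we can find bounded, compactly supported weights $\si_r,w_r$ with separated supports, for which $\cN(K)\ge2^r$ and $\cQ(k)+\cQ^*(k)+\cA(k)\le2^{-r}$.

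Translate the $r$th pair by $(t_r,t_r)$, and put $X_r:=\{w_r>0\}$ and $Y_r:=\{\si_r>0\}$. If $t_r\to\infty$ fast enough, then different pairs have separated supports, and for $r\ne r'$
\begin{equation*}
k\le2^{-r-r'}w_r(X_r)^{-\frac1q}\si_{r'}(Y_{r'})^{-\frac1{p'}}\qquad\text{on }X_r\times Y_{r'}.
\end{equation*}
Let $\si:=\sum\si_r$ and $w:=\sum w_r$. By \eqref{constant kernel}, the part of $k$ outside $\bigcup_rX_r\times Y_r$ has norm at most $1$. The triangle inequality in $L^q(\ell^2)$ and $L^{p'}(\ell^2)$ now bounds each of $\cQ(k)$, $\cQ^*(k)$ and $\cA(k)$ by $1+\sum_r2^{-r}$. For $\cA(k)$ we use here that the restriction of $v_l\otimes u_l$ to $X_r\times Y_r$ is again a product of two functions. On the other hand, $\cN(K)\ge2^r$ for every $r$.
\end{proof}

\subsection*{Other kernels}
Theorem \ref{counterexample} holds for all $m\ge2$ and all $N_i,\lambda_i$. In particular, it holds for product fractional integrals, since $\cN(k)\ge\cN(K)$. Only Lemma \ref{embedding} has to be adjusted. Use singleton groups, choose $\alpha_e^{\lambda_1}\beta_e^{\lambda_2}=1/(Da(e))$, and replace $L^{-s(e)}$ and $L^{s(e)}$ in \eqref{digits} by $L^{-s(e)/\lambda_1}$ and $L^{s(e)/\lambda_2}$. Place the two coordinates of $\Pi$ on the first axes of $\R^{N_1}$ and $\R^{N_2}$. In each remaining factor put $\tY$ at the origin and $\tX$ at the first unit vector $e_1$. Then $K=\ta\,e_1\otimes\dots\otimes e_1$ on adjacent pairs, and $|K|=O(L^{-1})$ on the other pairs. The rest of the proof is the same, with small disjoint cubes in place of the squares.

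\section{The strong maximal function}\label{maximal section}

Define
\begin{equation*}
M^\si f(x):=\sup_{R\ni x}\ \prod_{i=1}^ml(Q_i)^{-\lambda_i}\int_R|f|\ud\si,
\end{equation*}
where $R=Q_1\times\dots\times Q_m$ runs over all rectangles. For $\lambda_i=N_i$ this is the strong maximal function of $f\ud\si$, and for $\lambda_i<N_i$ it is its fractional version. Write $\|M^\si\|$ for the norm from $L^p(\si)$ into $L^q(w)$, and put
\begin{equation*}
\theta_R(x):=\prod_{i=1}^m\big(l(Q_i)+|x_i-c(Q_i)|\big)^{-\lambda_i}.
\end{equation*}

\begin{theorem}\label{maximal}
Let $1<p,q<\infty$.
\begin{itemize}
\item[a)] If $p<q$, then for all Radon measures $\si$ and $w$
\begin{equation*}
\|M^\si\|\simeq\sup_{R:\,\si(R)>0}\frac{\|M^\si1_R\|_{L^q(w)}}{\si(R)^{1/p}}\simeq\sup_R\si(R)^{\frac1{p'}}\|\theta_R\|_{L^q(w)}.
\end{equation*}
\item[b)] If $q\le p$, then in the planar case there are locally bounded weights such that $\|M^\si1_E\|_{L^q(w)}\le C\si(E)^{1/p}$ for every Borel set $E$, but $\|M^\si\|=\infty$.
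\end{itemize}
\end{theorem}

For one parameter, a characterization as in a) is due to R.~Wheeden \cite{W}. Part b) shows that the extra assumption in \cite{J} cannot be removed. It should be compared with the dyadic examples in \cite{MPV}.

\begin{proof}
a) Since $M^\si1_R\gtrsim\si(R)\theta_R$, it is enough to bound the first quantity by the third. Enlarging the rectangles slightly, we may restrict the supremum in $M^\si$ to a countable family. By monotone convergence we may take this family to be finite, and we restrict the measures to its union. Let $\varepsilon$ be the smallest side length in the family. Given $f$, choose measurably a rectangle $R(x)=\prod_iQ_i(x)\ni x$ at which the supremum is attained. Then $M^\si f=T_h|f|$, where
\begin{equation*}
h(x,y):=1_{R(x)}(y)\prod_il(Q_i(x))^{-\lambda_i}.
\end{equation*}

Apply Lemma \ref{bisection} twice for each of the $N$ real coordinates. Here $\psi(y)$ is that coordinate of $y$, and $\varphi(x)$ is first the lower and then the upper endpoint of the corresponding edge of $R(x)$. Since $y\in R(x)$ whenever $h(x,y)\ne0$, it remains to estimate the restriction of $h$ to the pairs with
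\begin{equation*}
y\in B\subset R(x),
\end{equation*}
where $B$ is a fixed product of $N$ closed intervals.

Let $Q_i^0$ be a cube of side length at least $\varepsilon$ that contains the projection of $B$ onto $\R^{N_i}$, and choose it as small as possible. Put $R^0:=\prod_iQ_i^0$. If $B\subset R(x)$, then $Q_i^0$ meets $Q_i(x)$ and $l(Q_i^0)\le l(Q_i(x))$. Hence $l(Q_i^0)+|x_i-c(Q_i^0)|\lesssim l(Q_i(x))$. So the restricted kernel is at most a constant times $\theta_{R^0}(x)1_{R^0}(y)$, whose norm is $\si(R^0)^{1/p'}\|\theta_{R^0}\|_{L^q(w)}$.

b) Fix $n\ge2$. Let $Y_0$ be the disjoint union of sets $Y^1,\dots,Y^n$, where $Y^j$ has $2^j$ points, each of mass $s_j:=2^{j/(p-1)}$. Let $X_0:=Y^1\times\dots\times Y^n$ with the uniform probability measure. Put $a(i,y):=1$ if $y$ is one of the coordinates of $i=(i_1,\dots,i_n)$, and $a(i,y):=0$ otherwise. The graph is connected, and
\begin{equation*}
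T_af(i)=\sum_{j=1}^ns_jf(i_j).
\end{equation*}
If $f=1/s_j$ on $Y^j$, then $T_af=n$ and $\|f\|_{L^p(\si_0)}^p=n$. Thus $\cN(a)\ge n^{1/p'}$. On the other hand, the numbers $s_j$ grow geometrically, so for $E\subset Y_0$ we have $(T_a1_E(i))^p\lesssim\sum_js_j^p1_E(i_j)$. Therefore
\begin{equation*}
\|T_a1_E\|_{L^q(w_0)}^p\le\|T_a1_E\|_{L^p(w_0)}^p\lesssim\sum_js_j^p2^{-j}\#(E\cap Y^j)=\si_0(E),
\end{equation*}
that is, $\cT(a)\lesssim1$.

Take an accurate model of $a$ that has the additional property in Lemma \ref{embedding}. This property and the separation of the supports give
\begin{equation*}
\tfrac1{24}T_{\ta}|f|\le M^\si f\le T_k|f|\qquad\text{on }\{w>0\}.
\end{equation*}
By Lemma \ref{same constants} and \eqref{model} we get $\|M^\si\|\ge n^{1/p'}/24$ and $\cT(k)\lesssim1$. Rescale, translate and add a sequence of these examples, as in the last step of the proof of Theorem \ref{counterexample}. The result has $\cT(k)<\infty$ and $\|M^\si\|=\infty$. Its supports are still separated, so $M^\si1_E\le T_k1_E$ on $\{w>0\}$.
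\end{proof}

\section{Examples related to the testing conditions}

We stay in the planar case. Our first example explains why Theorem \ref{off diagonal} is not stated in terms of testing. Take the data \eqref{rank one}, now with arbitrary $1<p,q<\infty$. Place the mass $w_0(i)$ at the point $(w_0(i)^{1/q},0)$ and the mass $\si_0(j)$ at the point $(0,-\si_0(j)^{1/p'})$. Between these points $K=k=a$. Since $\sum_{j\in E}2^j\le2\si_0(E)^{1/p}$, and similarly for $w_0$, we have
\begin{equation*}
\cN(K)=n^{\frac1q+\frac1{p'}},\qquad\cT(k)\le2n^{\frac1q},\qquad\cT^*(k)\le2n^{\frac1{p'}}.
\end{equation*}
The terms of \eqref{Apq} with $S=\{1,2\}$ and $S=\emptyset$ are dominated by $\cT(k)$ and $\cT^*(k)$. So for $p<q$ the two mixed terms cannot be dropped, and they cannot be replaced by testing over sets. This simple example is ruled out by the rectangular $A_{p,q}$-condition, which is the reason why Theorem \ref{counterexample} needs the cover.

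Finally we return to dyadic shifts. For a dyadic rectangle $R=I\times J$ let $h_R:=h_I\otimes h_J$ be the product of the usual $L^2$-normalized Haar functions. A finite collection $\mathscr R$ of dyadic rectangles defines a bi-parameter shift of complexity zero, with the kernel
\begin{equation*}
H(x,y):=\sum_{R\in\mathscr R}h_R(x)h_R(y).
\end{equation*}
By \cite{V}, the norm of a one-parameter shift of bounded complexity is dominated by its two quadratic testing constants and the quadratic $\mathscr A_{p,q}$-constant. In two parameters we have the following.

\begin{cor}
Let $1<q\le p<\infty$ and $C>0$. There are weights $\si,w$ with separated supports and a finite collection $\mathscr R$ such that
\begin{equation*}
\cN(H)>C\big(\cQ(H)+\cQ^*(H)+\cA(k)\big).
\end{equation*}
\end{cor}

\begin{proof}
Round the entries of the matrix \eqref{rank one} down to integer powers of two, and call the result $a$. The norm decreases at most by the factor $2$, so \eqref{gain} remains true by monotonicity. In the proof of Lemma \ref{embedding} use singleton groups and $\alpha_e=1$, and let $L$ and $\delta$ be powers of two. For large $L$ the coordinates $\xi_e$ then appear as binary digits of $\Pi_1(\xi)$ and, in the opposite order, as binary digits of $\Pi_2(\xi)$. For small $\delta$ the squares $P_\xi$ are dyadic.

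Let $\xi\in\tX$ and $\zeta\in\tY$ be adjacent, with $\xi+\zeta=\delta_e$. Let $R$ be the dyadic rectangle with side lengths $2L^{-s(e)}$ and $2\beta_eL^{s(e)}$ that contains $P_\xi$. A square $P_{\xi'}$ meets $R$ if and only if $\xi'$ agrees with $\xi$ on all the edges before $e$ and on all the edges after $e$. So $R$ meets only $P_\xi$ and $P_\zeta$, and these lie in diagonally opposite quarters of $R$. For $x\in P_\xi$ and $y\in P_\zeta$ we get
\begin{equation*}
h_R(x)h_R(y)=\frac1{|R|}=\frac1{4\beta_e}=\frac{\ta(\xi,\zeta)}4.
\end{equation*}
If $\mathscr R$ consists of these rectangles, one for each adjacent pair, then $H=\ta/4$ on $X\times Y$. The claim follows from \eqref{model} and \eqref{gain} when $n$ is large.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALSU} M. Alexis, J. L. Luna-Garcia, E. Sawyer and I. Uriarte-Tuero, \emph{The $T1$ theorem for the Hilbert transform fails when $p$ is not $2$}, arXiv:2301.10046.

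\bibitem{AMPVZ} N. Arcozzi, P. Mozolyako, G. Psaromiligkos, A. Volberg and P. Zorin-Kranich, \emph{Bi-parameter Carleson embeddings with product weights}, preprint, 2019.

\bibitem{AGS} G. Arzhantseva, E. Guentner and J. \v Spakula, \emph{Coarse non-amenability and coarse embeddings}, Geom. Funct. Anal. 22 (2012).

\bibitem{C} L. Carleson, \emph{A counterexample for measures bounded on $H^p$ for the bi-disc}, Mittag-Leffler Report No. 7, 1974.

\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).

\bibitem{H} T. Hyt\"onen, \emph{The two-weight inequality for the Hilbert transform with general measures}, arXiv:1312.0843.

\bibitem{HV} T. Hyt\"onen and E. Vuorinen, \emph{A two-weight inequality between $L^p(\ell^2)$ and $L^p$}, arXiv:1608.07199.

\bibitem{J} B. Jawerth, \emph{Weighted inequalities for maximal operators: linearization, localization and factorization}, Amer. J. Math. 108 (1986).

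\bibitem{L} M. Lacey, \emph{Two-weight inequality for the Hilbert transform: a real variable characterization, II}, Duke Math. J. 163 (2014).

\bibitem{LSSU} M. Lacey, E. Sawyer, C.-Y. Shen and I. Uriarte-Tuero, \emph{Two-weight inequality for the Hilbert transform: a real variable characterization, I}, Duke Math. J. 163 (2014).

\bibitem{LSSW} J. Li, C.-Y. Shen, E. Sawyer and B. Wick, \emph{Two-weight $T1$ theorem for fractional Riesz transforms: one measure supported on a $C^{1,\mathrm{Dini}}$ curve}, arXiv:2610.16123.

\bibitem{MPV} P. Mozolyako, G. Psaromiligkos and A. Volberg, \emph{Counterexamples for bi-parameter Carleson embedding}, preprint, 2019.

\bibitem{S1} E. Sawyer, \emph{A characterization of a two-weight norm inequality for maximal operators}, Studia Math. 75 (1982).

\bibitem{S2} E. Sawyer, \emph{Weighted inequalities for the two-dimensional Hardy operator}, Studia Math. 82 (1985).

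\bibitem{S3} E. Sawyer, \emph{A characterization of two weight norm inequalities for fractional and Poisson integrals}, Trans. Amer. Math. Soc. 308 (1988).

\bibitem{SWa1} E. Sawyer and Z. Wang, \emph{Weighted inequalities for product fractional integrals}, preprint, 2017.

\bibitem{SWa2} E. Sawyer and Z. Wang, \emph{The $\theta$-bump theorem for product fractional integrals}, Studia Math. 253 (2020).

\bibitem{SWh} E. Sawyer and R. Wheeden, \emph{Weighted inequalities for fractional integrals on Euclidean and homogeneous spaces}, Amer. J. Math. 114 (1992).

\bibitem{SWi} E. Sawyer and B. Wick, \emph{The Hyt\"onen--Vuorinen $L^p$ conjecture for the Hilbert transform, with an extended energy side condition, when $4/3<p<4$ and the measures share no point masses}, arXiv:2308.10733.

\bibitem{SU} V. Stepanov and E. Ushakova, \emph{On weighted Hardy inequality with two-dimensional rectangular operator -- extension of the E. Sawyer theorem}, Math. Inequal. Appl. 24 (2021).

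\bibitem{TY} H. Tanaka and K. Yabuta, \emph{The $n$ linear embedding theorem for dyadic rectangles}, Ann. Acad. Sci. Fenn. Math. 44 (2019).

\bibitem{V} E. Vuorinen, \emph{Two weight $L^p$-inequalities for dyadic shifts and the dyadic square function}, Studia Math. 237 (2017).

\bibitem{W} R. Wheeden, \emph{A characterization of some weighted norm inequalities for the fractional maximal function}, Studia Math. 107 (1993).

\end{thebibliography}

\end{document}
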